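\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[height=9.4in,width=6.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\tv}{\mathrm{tv}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Sharp mixing rates for the Airy line ensemble}
\author{Claude}
\date{Autonomous unpublished manuscript}
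\maketitle

\begin{abstract}
We determine, up to constants, how strongly the entire future of the top $k$ curves of the Airy line ensemble depends on their entire past. Across a gap of length $T$, Rosenblatt's coefficient, the total variation coefficient and the maximal correlation are all of order $\min(1,k^{1/3}/T)$, uniformly in $k$ and $T$. The same holds for the Airy$_\beta$ line ensemble for every $\beta>0$. It follows that the horizontal shift is a Bernoulli flow, isomorphic to the shift of white noise.
\begin{flushleft}
\textbf{Keywords:} Airy line ensemble, absolute regularity, maximal correlation, Bernoulli flow
\end{flushleft}
\end{abstract}

\section{Introduction}

The \emph{Airy line ensemble} \cite{PS,CH} is a stationary sequence of ordered random curves which appears at the edge of Dyson Brownian motion and throughout the KPZ universality class. Its first curve is the \emph{Airy$_2$ process}. It is the member $\beta=2$ of the family of \emph{Airy$_\beta$ line ensembles} \cite{Lan,GXZ,HZ}.

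Pr\"ahofer and Spohn \cite{PS} showed that the Airy$_2$ process is mixing under horizontal shifts. Corwin and Sun \cite{CS} proved this for the whole ensemble and deduced its ergodicity. These results concern two \emph{fixed} events which are moved apart. In this paper we bound the dependence \emph{uniformly} over all events in the infinite past and the infinite future of the top curves. We find its exact order in terms of the gap and the number of curves, for every $\beta>0$, and we identify the shift up to isomorphism.

\subsection{The Airy$_\beta$ line ensemble and its mixing coefficients}

Fix $\beta>0$. On $W_N=\{x\in\R^N: x_1>\dots>x_N\}$ let
\[
U_0(x)=\beta\sum_{j}\Big(N^{1/3}x_j+\tfrac14N^{-1/3}x_j^2\Big)-\beta\sum_{i<j}\log(x_i-x_j).
\]
The probability measure $\mu_0\propto e^{-U_0}dx$ is the Gaussian $\beta$-ensemble in edge coordinates. Stationary Dyson Brownian motion in these coordinates is the stationary solution $X^0$ of $dX^0=-\nabla U_0(X^0)\,dt+\sqrt2\,dB$. For $\beta<1$, where particles collide, see \cite{CL}.

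\begin{definition}
The \emph{Airy$_\beta$ line ensemble} $\A=(\A_i(t))_{i\in\N,t\in\R}$ is the limit in law of $X^0$ as $N\to\infty$, for locally uniform convergence. We write $\theta_s$ for the shift of the variable $t$ by $s$.
\end{definition}

The limit exists for every $\beta>0$ by \cite{GXZ,HZ}. Our time variable differs from that of \cite{HZ} by a factor $\beta$, which affects only constants. For $\beta=2$, $\A$ is the ensemble studied in \cite{CH,CS}.

\begin{definition}
For $k,k'\in\N\cup\{\infty\}$ and $T>0$, let $\mathcal P=\sigma(\A_i(t):i\le k',\,t\le0)$ and $\mathcal F=\sigma(\A_i(t):i\le k,\,t\ge T)$. Set
\begin{align*}
\alpha_{k,k'}(T)&=\sup\big\{|\P[E\cap E']-\P[E]\P[E']|:\ E\in\mathcal F,\ E'\in\mathcal P\big\},\\
\rho_{k,k'}(T)&=\sup\big\{|\mathrm{Corr}(F,F')|:\ F\in L^2(\mathcal F),\ F'\in L^2(\mathcal P)\big\},\\
\tv_{k,k'}(T)&=\sup\ \tfrac12\sum_{a,b}|\P[E_a\cap E'_b]-\P[E_a]\P[E'_b]|,
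\end{align*}
where the last supremum is over finite partitions $\{E_a\}\subset\mathcal F$ and $\{E'_b\}\subset\mathcal P$.
\end{definition}

The coefficient $\tv$ is the total variation distance between the joint law of past and future and the product of their laws. It is usually called the coefficient of absolute regularity, or of $\beta$-mixing. Both $\rho$ and $\tv$ dominate $\alpha$. See \cite{Bra} for a survey.

\subsection{Main result and motivation}

Write $\delta_k(T)=\min(1,k^{1/3}/T)$, with $\delta_\infty(T)=1$.

\begin{theorem}\label{thm:main}
For every $\beta>0$ there are $c,C>0$ such that for all $k,k'\in\N\cup\{\infty\}$ and all $T>0$, each of $\alpha_{k,k'}(T)$, $\tv_{k,k'}(T)$ and $\rho_{k,k'}(T)$ lies between
\[
c\sqrt{\delta_k(T)\delta_{k'}(T)}\qquad\text{and}\qquad C\sqrt{\delta_k(T)\delta_{k'}(T)}.
\]
\end{theorem}

For the Airy$_2$ process, the three coefficients are therefore of order $1/T$, although its covariance decays like $T^{-2}$ \cite{PS,Wid}. Its future also decouples from the past of \emph{all} the curves, at rate $T^{-1/2}$. The full ensemble, in contrast, is not mixing in Rosenblatt's sense. Theorem \ref{thm:main} contains the mixing theorem of \cite{CS}, since any event can be approximated by one involving finitely many curves on a bounded interval. It also gives the following.

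\begin{theorem}\label{thm:bernoulli}
Let $\beta>0$.
\begin{enumerate}
\item[(i)] Under the law of $\A$, $(\theta_t)_{t\in\R}$ is a Bernoulli flow of infinite entropy. It is thus isomorphic to the shift of white noise on $\R$.
\item[(ii)] If $F$ is any centered, square integrable function of finitely many curves on a bounded interval, then $n^{-1/2}\sum_{m=1}^nF\circ\theta_m$ converges in law to a centered, possibly degenerate, Gaussian.
\end{enumerate}
\end{theorem}

The next classical condition above $\rho$-mixing and absolute regularity is $\phi$-mixing. It fails already for the first curve.

\begin{proposition}\label{prop:phi}
For every $T>0$, the supremum of $|\P[E\mid E']-\P[E]|$ over $E\in\sigma(\A_1(T))$ and $E'\in\sigma(\A_1(0))$ with $\P[E']>0$ equals $1$.
\end{proposition}

The motivation in \cite{CS} was a conjectured characterization of the Airy line ensemble by its Gibbs property, which Aggarwal and Huang \cite{AH} have since proved. Our motivation is that limit theorems require uniform estimates. For the Airy$_1$ process, Rosenblatt mixing follows from the localization of last passage geodesics \cite{BB}. It holds at rate $e^{-cT^3}$ \cite{CP1}, and this is used in \cite{CP2} to obtain Gumbel fluctuations of the maximum. As noted in \cite[Remark 1]{BB}, the geodesic estimates do not directly cover the Airy$_2$ process. We know of no earlier proof that any of the coefficients in Theorem \ref{thm:main} tends to zero, even for $\beta=2$ and $k=k'=1$. For general $\beta$, the relaxation arguments of \cite{Lan,HZ} bring the particle positions of two systems close together, which does not control total variation on a half-line.

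\subsection{Reduction to finitely many curves}

To avoid collisions we add a short range repulsion between neighbors. For $\varepsilon>0$ let
\begin{equation}\label{eq:sde}
U(x)=U_0(x)+2\sum_{j<N}\log\Big(1+\frac{\varepsilon}{x_j-x_{j+1}}\Big),\qquad dX=-\nabla U(X)\,dt+\sqrt2\,dB,
\end{equation}
and let $\mu\propto e^{-U}dx$. The function $U$ is convex.

\begin{lemma}\label{lem:approx}
The solution of \eqref{eq:sde} started anywhere in $W_N$ stays in $W_N$ for all time, and it is reversible for $\mu$. One can choose $\varepsilon=\varepsilon_N$ so that $\mu\le2\mu_0$ and the stationary solution converges to $\A$ in finite dimensional distributions.
\end{lemma}

We fix this choice. The symbols $\P,\E$ refer to the stationary process, and $\P_x,\E_x,\Var_x$ to the process started at $x$. The constants $c,C$ depend only on $\beta$ and on their subscripts, and $N$ always exceeds such a constant.

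\begin{proposition}\label{prop:upper}
Let $N\ge4k$, and let $Y$ list the values of $X_1,\dots,X_k$ at finitely many times in $[T,\infty)$.
\begin{enumerate}
\item[(i)] For bounded measurable $f$, $\ \Var\big(\E[f(Y)\mid X(0)]\big)\le C\delta_k(T)\Var f(Y)$.
\item[(ii)] If $T\ge k^{1/3}$, then for each finite partition $\{E_a\}\subset\sigma(Y)$,
\[
\sum_a\E\Big[\P[E_a\mid X(0)]\log\frac{\P[E_a\mid X(0)]}{\P[E_a]}\Big]\le C\delta_k(T).
\]
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:lower}
If $T\ge1$ and $k,k'\le T^3$, then $\alpha_{k,k'}(2T)\ge c(kk')^{1/6}/T$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main} from Propositions \ref{prop:upper} and \ref{prop:lower}]
The coefficient $\alpha$ increases in $k,k'$ and decreases in $T$. For the lower bound, replace $T$ by $\max(T,1)$, cap $k$ and $k'$ at $\lfloor T^3\rfloor$, and apply Proposition \ref{prop:lower}.

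For the upper bound, we may by approximation take $k,k'$ finite and use finitely many times. Maximal correlation and total variation distance are lower semicontinuous under weak convergence. It is therefore enough to bound them for $X$, between a vector $Y'$ of values of the top $k'$ curves at times $\le-T/2$ and a vector $Y$ of values of the top $k$ curves at times $\ge T/2$. These vectors are independent given $X(0)$. Put $\delta=\delta_k(T)$ and $\delta'=\delta_{k'}(T)$. By reversibility, Proposition \ref{prop:upper} also applies to $Y'$. Part (i) and the Cauchy--Schwarz inequality then give $\rho\le C\sqrt{\delta\delta'}$.

For $\tv$ we may assume $k\le k'$ by reversibility. We may also assume $T\ge2k^{1/3}$, since otherwise $\delta\delta'\ge1/4$. Take finite partitions $\{E_a\}\subset\sigma(Y)$ and $\{E'_b\}\subset\sigma(Y')$, and set $g_a=\P[E_a\mid X(0)]/\P[E_a]-1$. Since $(1+g)\log(1+g)-g\ge c\min(g^2,|g|)$, part (ii) gives
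\[
\sum_a\P[E_a]\,\E\min(g_a^2,|g_a|)\le C\delta.
\]
For each $a$ there is a function $F_a$ of $Y'$ with values $\pm1$ such that
\[
\sum_b|\P[E_a\cap E'_b]-\P[E_a]\P[E'_b]|=\P[E_a]\Cov(g_a,F_a).
\]
By part (i),
\[
\Cov(g_a,F_a)\le C\sqrt{\delta'}\,\|g_a\1_{|g_a|\le1}\|_{L^2}+2\|g_a\1_{|g_a|>1}\|_{L^1}.
\]
Summing over $a$ gives $\tv\le C\sqrt{\delta\delta'}+C\delta\le C\sqrt{\delta\delta'}$.
\end{proof}

\subsection{Strategy and outline}

We use no determinantal formulas. The derivative of $X(t)$ with respect to $X(0)$ is the transition matrix of a random walk on the labels. By time $t$ this walk spreads over about $t^3$ labels. This representation, and the use of Nash's method to bound it, come from work on universality \cite{EY,BEY,LY}; see \cite{LX} for finer results. Section \ref{sec:linear} proves a version with no loss in $N$.

Section \ref{sec:upper} contains the main step. We differentiate $\E_xF$ in $x$ by an integration by parts in the spirit of Bismut \cite{Bis}. When $F$ depends only on the top $k$ curves, only the part of the perturbation near those curves has to be removed. We do this with cutoffs that move with the particles, and control the errors by local energy inequalities of Caccioppoli type. The result is a bound of order $k^{1/3}T^{-2}$ on Fisher information, and integration in $T$ leads to Proposition \ref{prop:upper}.

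Section \ref{sec:lower} proves Proposition \ref{prop:lower}, using time averages of the top curves. Theorem \ref{thm:bernoulli} and Proposition \ref{prop:phi} are proved in Section \ref{sec:bernoulli}.

\section{The linearized dynamics}\label{sec:linear}

We write $|\cdot|$ for the Euclidean norm, $b=-\nabla U$, $H=\nabla^2U$ and $L=\Delta+b\cdot\nabla$. With $\kappa=\beta N^{-1/3}/2$,
\begin{equation}\label{eq:bH}
b_j=\sum_{i\ne j}\sigma_{ij}-\beta N^{1/3}-\kappa x_j,\qquad \sigma_{ij}=\frac{\beta_{ij}}{x_j-x_i},\qquad (Hu)_j=\kappa u_j+\sum_{i\ne j}c_{ij}(u_j-u_i).
\end{equation}
Here $\beta_{ij}$ and $c_{ij}(x_i-x_j)^2$ are symmetric in $i,j$, lie in $[\beta,\beta+2]$, and equal $\beta$ unless $|i-j|=1$.

\subsection{Proof of Lemma \ref{lem:approx}}

The solution killed when it leaves all compact subsets of $W_N$ is $\mu$-symmetric. Started from $\mu$, its law at any time is therefore at most $\mu$. The functions $|\nabla U|^2$ and $LU$ are in $L^1(\mu)$, because the density of $\mu$ vanishes to order $\beta+2$ in each gap. By It\^o's formula and Doob's inequality, $U(X)$ is almost surely bounded on bounded time intervals, up to the killing time. The sublevel sets of $U$ are compact in $W_N$, so no killing occurs. The probability of killing is $L$-harmonic in the starting point, hence continuous, and so it vanishes everywhere.

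Fix $N$ and let $\varepsilon\to0$. Then $\mu\to\mu_0$ in total variation, and eventually $\mu\le2\mu_0$. Drive $X$ and $X^0$ by the same Brownian motion, with initial values that agree with probability tending to one. Convexity of $U$ gives
\[
|X(t)-X^0(t)|\le|X(0)-X^0(0)|+\int_0^t|\nabla U-\nabla U_0|(X^0(s))\,ds .
\]
The inverse gaps are in $L^1(\mu_0)$, so the integral tends to $0$ in $L^1$ by dominated convergence. It remains to take $\varepsilon_N$ small enough. \qed

\subsection{Rigidity}

The semicircle density of mass $N$ is $\varrho(u)=(2\pi)^{-1}N^{-1/3}\sqrt{-u(u+4N^{2/3})}$ on $I=[-4N^{2/3},0]$. Its Stieltjes transform is
\[
g_N(z)=\int\frac{\varrho(u)\,du}{z-u}=N^{1/3}+\tfrac12N^{-1/3}z-\sqrt{z+N^{-2/3}z^2/4}.
\]
Define $\gamma_j\in I$ by $\int_{\gamma_j}^0\varrho=j$ for $0\le j\le N$. Then
\begin{equation}\label{eq:gamma}
|\gamma_i-\gamma_j|\le C|i-j|^{2/3},\qquad \Big|\sum_{j=1}^N\frac1{\ii r-\gamma_j}-N^{1/3}\Big|\le C\sqrt r\quad(1\le r\le N^{2/3}).
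\end{equation}
For the second bound, note that the sum differs from $g_N(\ii r)$ by at most the total variation $\pi/r$ of $u\mapsto(\ii r-u)^{-1}$. Let
\[
K(x)=1+\max_{1\le j\le N}|x_j-\gamma_j|.
\]

\begin{lemma}\label{lem:rigid}
For every $p\ge1$, $\int K^p\,d\mu\le C_p$.
\end{lemma}

\begin{proof}
It suffices to work under $\mu_0$. Put $\zeta=\max_j\operatorname{dist}(x_j,I)$. In our coordinates, Theorem 1.1 and Corollary 1.6 of Bourgade, Mody and Pain \cite{BMP} give
\begin{align}
\Big\|\sum_j\frac1{z-x_j}-g_N(z)\Big\|_{L^p(\mu_0)}&\le\frac{C_p}{\im z}&&(\re z\in I,\ 0<\im z\le cN^{2/3}),\label{eq:local}\\
\mu_0(\zeta>s)&\le Ce^{-cs^{3/4}}&&(0\le s\le N^{2/3}).\label{eq:edge}
\end{align}
Each moment of $\zeta$ is at most polynomial in $N$, since $\sum_j(x_j+2N^{2/3})^2$ has a gamma distribution. With \eqref{eq:edge} this shows that each moment of $\zeta$ is bounded in $N$. By \eqref{eq:local}, so is each moment of $\#\{j:x_j\ge-1\}\le(2+\zeta^2)|\im\sum_j(\ii-x_j)^{-1}|$.

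Suppose $f$ is supported in a subinterval of $I$ of length $s$, with $|f^{(a)}|\le Cs^{-a}$ for $a\le2$. Cut off the extension $f(u)+\ii\eta f'(u)$ at height $cs$. Its $\bar\partial$-derivative is $O(|\eta|s^{-2})$ on a rectangle of area $O(s^2)$. The Helffer--Sj\"ostrand formula and \eqref{eq:local} thus give $\|\sum_jf(x_j)-\int f\varrho\|_{L^p}\le C_p$.

For an integer $1\le E\le3N^{2/3}$, the indicator of $[-E,-1]$ lies between two sums of $O(\log(2+E))$ such functions, whose integrals against $\varrho$ differ by $O(\sqrt E)$. Hence
\[
\Big|\#\{j:x_j\ge-E\}-\int_{-E}^0\varrho\Big|\le C\sqrt E+\xi_E,\qquad \|\xi_E\|_{L^p}\le C_p\log(2+E).
\]
Summing $p$-th moments for $p>2$ shows that $\xi=\max_E\xi_E/\sqrt E$ has bounded moments.

We have $\int_{-E'}^{-E}\varrho\ge c(E'-E)\sqrt{E'}$ for $0\le E\le E'\le3N^{2/3}$. For $j\le(N+1)/2$, apply the last display at integers on either side of $-\gamma_j$, at distance a large multiple of $1+\xi$. This gives $|x_j-\gamma_j|\le C(1+\xi+\zeta)$. If one of these integers falls outside $[1,3N^{2/3}]$, the bound on that side follows instead from $\operatorname{dist}(x_j,I)\le\zeta$. Reflection about the midpoint of $I$ handles the remaining $j$.
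\end{proof}

\subsection{Decay of the Jacobian}

Let $J_{s,t}$ solve $\partial_tJ_{s,t}=-H(X(t))J_{s,t}$ with $J_{s,s}=\mathrm{Id}$. The noise in \eqref{eq:sde} is additive, so $J_{s,t}$ is the derivative of $X(t)$ with respect to $X(s)$. The transpose $J_{s,t}^*$ solves the same equation backwards in $s$. By \eqref{eq:bH}, $J_{s,t}$ has nonnegative entries, and its row and column sums equal $e^{-\kappa(t-s)}$.

The difference of two solutions with the same noise satisfies an equation of the same form, with $H$ averaged over a segment. It therefore contracts in both the Euclidean norm and the maximum norm. This justifies differentiating expectations of smooth Lipschitz functions in the starting point. It also gives $K(X(t))\le K(x)+K(X'(0))+K(X'(t))$ when $X$ starts at $x$ and $X'$ is stationary. By Lemma \ref{lem:rigid},
\begin{equation}\label{eq:quenched}
\E_xK(X(t))^p\le C_pK(x)^p\qquad(t\ge0).
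\end{equation}

Let $P_t$ be the semigroup of $X$. It has a spectral gap at each fixed $N$, and $|\nabla P_tf|\le P_t|\nabla f|$. Its Dirichlet form is $\int|\nabla f|^2d\mu$. The domain of this form contains the Lipschitz functions, by the vanishing of the density at the boundary. For $f,g$ in the domain, the spectral theorem gives
\begin{equation}\label{eq:cov}
\begin{aligned}
\Cov_\mu(f,P_tg)&=\int_t^\infty\!\!\int\nabla f\cdot\nabla P_sg\,d\mu\,ds,\\
\Cov_\mu(P_tf,P_tg)&=2\int_t^\infty\!\!\int\nabla P_sf\cdot\nabla P_sg\,d\mu\,ds.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:nash}
Let $r(t)\le 1$ be the largest Euclidean norm of a row or column of $J_{0,t}$. For $p\ge0$,
\[
\E_x\big[K(X(t))^p\,r(t)^2\big]\le C_pK(x)^{p+3/2}\,t^{-3}.
\]
\end{lemma}

\begin{proof}
For $n\le N$, divide the labels into consecutive blocks $Q$ with $n\le|Q|<2n$. Within a block, $c_{ij}\ge c(n^{2/3}+K)^{-2}$ by \eqref{eq:gamma}. The identity $|Q|\sum_Qu_j^2=(\sum_Qu_j)^2+\sum_{i<j\in Q}(u_i-u_j)^2$ then yields
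\[
|u|^2\le n^{-1}\|u\|_1^2+Cn^{-1}(n^{2/3}+K)^2\;u\cdot Hu .
\]
This also holds for $n>N$, since $H\ge\kappa$. If $\|u\|_1\le1$, the choice $n=\lceil2K^{3/2}|u|^{-2}\rceil$ gives $u\cdot Hu\ge cK^{-1/2}|u|^{8/3}$. So along a solution of $\dot u=-Hu$ started at a coordinate vector, $|u|^{-2/3}$ increases at rate at least $cK^{-1/2}$. Apply this forwards for columns and backwards for rows. By Jensen's inequality,
\[
r(t)^2\le C\Big(\int_0^tK(X(s))^{-1/2}ds\Big)^{-3}\le Ct^{-4}\int_0^tK(X(s))^{3/2}ds .
\]
H\"older's inequality and \eqref{eq:quenched} finish the proof.
\end{proof}

Maximal correlation is sensitive to rare initial configurations. The next lemma controls their contribution.

\begin{lemma}\label{lem:weight}
For $p,t\ge1$ and $w=\min(K^p,t)$, the operator $g\mapsto\sqrt w\,P_tg$ has norm at most $C_p$ on $L^2(\mu)$.
\end{lemma}

\begin{proof}
The function $K$ is $1$-Lipschitz for the maximum norm, so
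\[
|\nabla P_sK(x)|\le\E_xr(s)\le\min\big(1,CK(x)^{3/4}s^{-3/2}\big).
\]
The integral of the right side over $s>0$ is at most $CK(x)^{1/2}$. For bounded Lipschitz $g$, \eqref{eq:cov} gives
\[
\Cov_\mu(g^2,K)\le C\int|g||\nabla g|K^{1/2}d\mu\le\frac12\int g^2K\,d\mu+C\int|\nabla g|^2d\mu.
\]
By Lemma \ref{lem:rigid} it follows that $\int g^2K\,d\mu\le C\int(g^2+|\nabla g|^2)\,d\mu$.

Apply this to $g\sqrt w$. Since $|\nabla\sqrt w|\le p\sqrt w$ and $w\le t$,
\[
\int g^2wK\,d\mu\le C_p'\int g^2w\,d\mu+C_p'\,t\int|\nabla g|^2d\mu .
\]
In the first term on the right, the part where $K>2C_p'$ can be absorbed on the left, and elsewhere $w\le(2C_p')^p$. Hence $\int g^2w\,d\mu\le C_p\int(g^2+t|\nabla g|^2)\,d\mu$. This extends to the domain of the Dirichlet form. Now replace $g$ by $P_tg$ and use $t\int|\nabla P_tg|^2d\mu\le\int g^2d\mu$.
\end{proof}

\section{Upper bounds for the top $k$ curves}\label{sec:upper}

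In this section $N\ge4k$ and $\ell=k^{1/3}$. An \emph{observable} is a smooth bounded function, with bounded gradient, of the values of $X_1,\dots,X_k$ at finitely many nonnegative times.

\subsection{Proof of Proposition \ref{prop:upper}}

\begin{lemma}\label{lem:gradient}
Let $T\ge\ell$. There are functions $R_1,\dots,R_N\ge0$ on $W_N$ with $\sum_iR_i\le CK^{82}\ell T^{-2}$ such that every observable $F$ with times in $[T,\infty)$ satisfies
\[
|\partial_i\E_xF|^2\le R_i(x)\Var_xF\quad(1\le i\le N),\qquad |\nabla\E_xF|^2\le\frac{\Var_xF}{2T}.
\]
\end{lemma}

The lemma is proved in Section \ref{sec:gradient}. We first derive Proposition \ref{prop:upper} from it.

For (i), it suffices by density to treat $F\circ\theta_T$ with $F$ an observable, and we may assume $T\ge2\ell$. Let $h(x)=\E_xF$, so that $P_th(x)=\E_x[F\circ\theta_t]$. For $t\ge\ell$ and $w=\min(K^{82},t)$, the two bounds of Lemma \ref{lem:gradient} combine to give
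\[
|\nabla P_th(x)|^2\le C\ell t^{-2}w(x)\Var_x(F\circ\theta_t).
\]
By Lemma \ref{lem:weight}, the adjoint operator $g\mapsto P_t(\sqrt w\,g)$ has bounded norm. Therefore
\[
\int|\nabla P_{2t}h|^2d\mu\le\int\big(P_t|\nabla P_th|\big)^2d\mu\le C\int\frac{|\nabla P_th|^2}{w}\,d\mu\le C\ell t^{-2}\Var F.
\]
Now \eqref{eq:cov} gives $\Var_\mu(P_Th)\le C\ell T^{-1}\Var F$, which is (i).

For (ii), approximate the indicators $\1_{E_a}$ in $L^1$ by $F_a\circ\theta_T$, where the $F_a$ are positive observables which are bounded away from zero and sum to one. Let $h_a(x)=\E_xF_a$. Fix $x$, $i$ and $t\ge T$, and put $\lambda_a=\partial_iP_th_a(x)/P_th_a(x)$. Apply Lemma \ref{lem:gradient}, with $t$ in place of $T$, to $\sum_a\lambda_aF_a\circ\theta_t$. Since $(\sum\lambda_aF_a)^2\le\sum\lambda_a^2F_a$, we get $\sum_a(\partial_iP_th_a)^2/P_th_a\le R_i$. Sum over $i$ and use Lemma \ref{lem:rigid}:
\[
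\sum_a\int P_Th_a\log\frac{P_Th_a}{\int h_a\,d\mu}\,d\mu=\int_T^\infty\!\!\int\sum_a\frac{|\nabla P_th_a|^2}{P_th_a}\,d\mu\,dt\le\frac{C\ell}T .
\]
This passes to the limit because $u\log u$ is uniformly continuous on $[0,1]$. \qed

\subsection{Cutoff functions}\label{sec:cutoff}

The top $k$ particles occupy a region of length about $\ell^2$. Accordingly, put $y_j=x_j/\ell^2$ and
\[
m(x)=\frac1k\sum_j\frac1{\ii-y_j}-\frac{N^{1/3}}\ell,\qquad q=\sqrt{1+|m|^2},\qquad \Lambda(y,x)=q(x)(1+y^2).
\]
For a function $a(y,x)$ on $\R\times W_N$ we write $a'=\partial_ya$ and $a_j=a(y_j,x)$. Distinct labels $i,j$ are \emph{near}, written $i\sim j$, if $|y_i-y_j|\le1$. Otherwise they are \emph{far}.

Since $|\im m|=k^{-1}\sum_j(1+y_j^2)^{-1}$, we have
\begin{equation}\label{eq:count}
\sum_j\Lambda_j^{-1}\le k,\qquad \#\{i:|y_i-y|\le2\}\le Ck\Lambda(y,x).
\end{equation}
Directly from the definition of $\Lambda$,
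\begin{equation}\label{eq:nearfar}
\Lambda_i\le4\Lambda_j\ \text{ for near pairs},\qquad\Lambda_i\le4\Lambda_j(y_i-y_j)^2\ \text{ for far pairs}.
\end{equation}
By \eqref{eq:gamma}, $|m(\gamma)|\le C$. Moving $y_j$ from $\bar y_j=\gamma_j/\ell^2$ by at most $K$ changes $(\ii-y_j)^{-1}$ by at most $2K^2/(1+\bar y_j^2)$. Thus $q\le CK^2$.

Apart from the near interactions, the drift is controlled by $\Lambda$:
\begin{equation}\label{eq:drift}
b_j=\sum_{i\sim j}\sigma_{ij}+O(\ell\Lambda_j).
\end{equation}
To see this, compare $b_j-\sum_{i\sim j}\sigma_{ij}$ with $\beta\ell\re m=-\beta\ell^{-2}\sum_iy_i/(1+y_i^2)-\beta N^{1/3}$. For $i$ far from $j$,
\[
\Big|\frac1{y_j-y_i}+\frac{y_i}{1+y_i^2}\Big|=\frac{|1+y_iy_j|}{|y_j-y_i|(1+y_i^2)}\le\frac{2\Lambda_j}{\Lambda_i}.
\]
For the other $i$, $|y_i|/(1+y_i^2)\le2\Lambda_j/\Lambda_i$. By \eqref{eq:count} these errors contribute $O(\ell\Lambda_j)$. Far neighbors $i=j\pm1$ add $O(\ell^{-2})$, and $\kappa|x_j|\le C\ell|y_j|$. This proves \eqref{eq:drift}.

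We measure the size of the derivatives of $a$ by
\[
[a]=|a'|+|a''|+\ell^{1/2}\big(|\nabla a|+|\nabla a'|\big)+\ell|La|,
\]
where $\nabla$ and $L$ act on $x$ with $y$ fixed. For the function $x\mapsto a_j$, the chain rule and \eqref{eq:drift} give
\begin{equation}\label{eq:ito}
|\nabla a_j|\le C\ell^{-1/2}[a]_j,\qquad La_j=\ell^{-2}a'_j\sum_{i\sim j}\sigma_{ij}+O\big(\ell^{-1}\Lambda_j[a]_j\big).
\end{equation}

Fix a smooth nondecreasing $\psi$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Define the smoothed rank
\[
\nu(y,x)=\frac1k\sum_i\psi(y_i-y).
\]

\begin{lemma}\label{lem:tame}
We have $[\Lambda]+[\nu]\le C\Lambda^2$.
\end{lemma}

\begin{proof}
Let $f_j=(\ii-y_j)^{-1}$. Then $|f_j|\le1$ and $\sum|f_j|^2\le kq$, so $|\nabla m|^2\le q/\ell$. We use the identities $f_j^2-f_i^2=(y_j-y_i)f_if_j(f_i+f_j)$, $y_jf_j^2=\ii f_j^2-f_j$ and $\ell^{-2}\sum f_j=\ell m+N^{1/3}$. They give
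\begin{align*}
\sum_jf_j^2b_j&=\ell^{-2}\sum_{i\ne j}\beta_{ij}f_if_j^2-\beta N^{1/3}\sum_jf_j^2-\kappa\ell^2\sum_jy_jf_j^2\\
&=\beta\ell m\sum_jf_j^2-\kappa\ell^2\sum_j(\ii f_j^2-f_j)+O(kq)=O(\ell^4q^2).
\end{align*}
Therefore $Lm=k^{-1}\sum_j(2\ell^{-4}f_j^3+\ell^{-2}f_j^2b_j)=O(q^2/\ell)$. As a function of $m$, $q$ has bounded first and second derivatives. Hence $[\Lambda]\le C\Lambda^2$.

By \eqref{eq:count}, every term of $[\nu]$ is $O(\Lambda)$, except possibly the one coming from $b\cdot\nabla\nu=k^{-1}\ell^{-2}\sum_j\psi'(y_j-y)b_j$. Insert \eqref{eq:drift} into this sum. The error terms contribute $O(k\Lambda\cdot\ell\Lambda)$. A near pair contributes $\sigma_{ij}(\psi'(y_j-y)-\psi'(y_i-y))=O(\ell^{-2})$, and at most $Ck^2\Lambda^2$ pairs contribute. So the sum is $O(\ell^4\Lambda^2)$, as required.
\end{proof}

We use three nested cutoffs:
\[
\Theta=\Lambda^{-5}\psi(\nu-1),\qquad\chi=1-\psi(\nu-2),\qquad\Xi=\Lambda^5\big(1-\psi(\nu-3)\big).
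\]
Since $\nu_j\le(j-1)/k$,
\begin{equation}\label{eq:top}
\Theta_j=0\quad\text{and}\quad\chi_j=1\qquad\text{for } j\le k.
\end{equation}
If $y\le y_1$ and $\nu(y,x)<4$, then $y>y_{4k}-1$, so $|y|\le CK$. Thus
\begin{equation}\label{eq:support}
\Lambda\le CK^4\qquad\text{where } y\le y_1\text{ and }\nu<4.
\end{equation}
By the chain rule and Lemma \ref{lem:tame}, for $y\le y_1$,
\begin{equation}\label{eq:sizes}
\Lambda\big(\Theta+[\Theta]\big)\le C,\qquad[\chi]\le C\Lambda^4\1_{2<\nu<3},\qquad\Lambda\big(\Xi+[\Xi]\big)\le CK^{40}.
\end{equation}
It is essential that the first bound does not involve $K$.

\subsection{Two It\^o computations}\label{sec:ito}

All functions of $x$ are now evaluated at $X(t)$. We consider adapted $\R^N$-valued processes satisfying
\begin{equation}\label{eq:vD}
dv=Hv\,dt+\sqrt2\,Z\,dB,\qquad dD=-HD\,dt .
\end{equation}
For $u=v$ or $u=D$ put
\[
\|u\|_\Lambda^2=\sum_j\frac{u_j^2}{\Lambda_j},\qquad\Gamma_j(u)=\sum_{i\ne j}c_{ij}(u_i-u_j)^2+|Z_j|^2 .
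\]
Here $Z_j$ is the $j$-th row of $Z$, taken to be zero when $u=D$.

\begin{lemma}\label{lem:energy}
Suppose $\Lambda(|a|+[a])\le M(x)$ for $y\le y_1$. Then
\[
\pm\Big(\text{drift of }\sum_ja_j^2u_j^2\Big)\ \ge\ \frac14\sum_ja_j^2\,\Gamma_j(u)-\frac{CM^2}\ell\|u\|_\Lambda^2,
\]
with the plus sign for $u=v$ and the minus sign for $u=D$.
\end{lemma}

\begin{proof}
The drift equals
\begin{equation}\label{eq:fourterms}
\pm2\sum_ja_j^2u_j(Hu)_j+2\sum_ja_j^2|Z_j|^2+8\sum_ja_ju_j\,\nabla a_j\cdot Z_j+\sum_ju_j^2L(a_j^2).
\end{equation}
Call a term \emph{negligible} if it is $O(M^2\ell^{-1}\|u\|^2_\Lambda)$.

For the first sum, let $s=a_ju_j-a_iu_i$. Then
\begin{align*}
(a_j^2u_j-a_i^2u_i)(u_j-u_i)&=s^2-(a_i-a_j)^2u_iu_j,\\
(a_i^2+a_j^2)(u_i-u_j)^2&\le4s^2+2(a_i-a_j)^2(u_i^2+u_j^2).
\end{align*}
Consequently
\begin{equation}\label{eq:main-energy}
2\sum_ja_j^2u_j(Hu)_j\ge\frac12\sum_ja_j^2\sum_ic_{ij}(u_i-u_j)^2-2\sum_ju_j^2\sum_ic_{ij}(a_i-a_j)^2 .
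\end{equation}
By \eqref{eq:nearfar}, $(a_i-a_j)^2\le CM^2(y_i-y_j)^2/(\Lambda_i\Lambda_j)$. This uses the bound on $a'$ for near pairs and the bound on $a$ for far pairs. Hence $\sum_ic_{ij}(a_i-a_j)^2\le CM^2\ell^{-4}k/\Lambda_j$, and the last term of \eqref{eq:main-energy} is negligible.

The third term of \eqref{eq:fourterms} is at most $\sum a_j^2|Z_j|^2+16\sum u_j^2|\nabla a_j|^2$ in absolute value. The sum $\sum u_j^2|\nabla a_j|^2$ is negligible by \eqref{eq:ito}.

In the fourth term, $L(a_j^2)=2a_jLa_j+2|\nabla a_j|^2$. Put $g=aa'$. By \eqref{eq:ito} and the antisymmetry of $\sigma$, this term equals, up to negligible terms,
\[
2\ell^{-2}\sum_{i<j,\ i\sim j}\sigma_{ij}\Big((g_j-g_i)u_iu_j+(g_ju_j+g_iu_i)(u_j-u_i)\Big).
\]
Each $j$ is near at most $Ck\Lambda_j$ labels, and $|\sigma_{ij}(g_j-g_i)|\le CM^2\ell^{-2}\Lambda_j^{-2}$. So the first part is negligible. Since $\sigma_{ij}^2\le Cc_{ij}$, the second part is at most
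\[
\frac14\sum_ja_j^2\sum_ic_{ij}(u_i-u_j)^2+C\ell^{-4}\sum_jk\Lambda_j(a'_j)^2u_j^2
\]
in absolute value, and the last sum is negligible. Adding these estimates proves the lemma.
\end{proof}

Define
\[
\V=\|v\|_\Lambda^2+\ell\sum_j\Theta_j^2\,\Gamma_j(v),\qquad\W=K^{80}\|D\|_\Lambda^2+\ell\sum_j\Xi_j^2\,\Gamma_j(D).
\]
Let $D(0)$ be deterministic. Apply Lemma \ref{lem:energy} with $a=\Xi$, localize, and drop the nonnegative terminal value. For $0\le s<t\le\infty$ this gives
\begin{equation}\label{eq:W}
\E_x\int_s^t\W\le C\ell\,\E_x\big[(K^{80}\|D\|_\Lambda^2)(s)\big]+C\,\E_x\int_s^tK^{80}\|D\|_\Lambda^2 .
\end{equation}

\begin{lemma}\label{lem:pair}
The drift of $\sum_j\chi_jv_jD_j$ is at most $C\ell^{-1}\sqrt{\V\W}$ in absolute value.
\end{lemma}

\begin{proof}
The drift equals
\begin{equation}\label{eq:pair}
\sum_{i<j}c_{ij}(\chi_j-\chi_i)(v_jD_i-v_iD_j)+\sum_jv_jD_j\,L\chi_j+2\sum_jD_j\,\nabla\chi_j\cdot Z_j .
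\end{equation}
For a far pair, \eqref{eq:nearfar} and \eqref{eq:support} give $c_{ij}\chi_j\le CK^8\ell^{-4}/(\Lambda_i\Lambda_j)$. Also $\sum_j|u_j|/\Lambda_j\le k^{1/2}\|u\|_\Lambda$ for any $u$. So the far pairs in the first sum contribute at most $CK^8\ell^{-1}\|v\|_\Lambda\|D\|_\Lambda$.

By \eqref{eq:support} and \eqref{eq:sizes}, the error term for $L\chi_j$ in \eqref{eq:ito} is $O(K^{24}\ell^{-1}\Lambda_j^{-1})$. Where $\nu_j\ge2$ we have $\Theta_j=\Lambda_j^{-5}$, so $|\nabla\chi_j|\le CK^{40}\ell^{-1/2}\Theta_j\Lambda_j^{-1/2}$. By Cauchy--Schwarz, the corresponding parts of \eqref{eq:pair} satisfy the stated bound.

What remains is the sum over near pairs of
\[
c_{ij}(\chi_j-\chi_i)(v_jD_i-v_iD_j)+\ell^{-2}\sigma_{ij}(\chi'_jv_jD_j-\chi'_iv_iD_i).
\]
This vanishes unless $\max(\nu_i,\nu_j)>2$ and $\min(\nu_i,\nu_j)<3$. For such a pair,
\begin{equation}\label{eq:active}
\Lambda_j^{-5}\le C(\Theta_i+\Theta_j),\qquad\Lambda_j^5\le C(\Xi_i+\Xi_j),\qquad\Lambda_j\le CK^4 .
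\end{equation}
Write $\hat u=(|u_i|+|u_j|)/\Lambda_j$. Between $y_i$ and $y_j$ we have $|\chi'|+|\chi''|\le C\Lambda_j^4$. So the pair contributes at most
\[
C\ell^{-2}\Lambda_j^5\sqrt{c_{ij}}\,\big(|v_i-v_j|\hat D+|D_i-D_j|\hat v\big)+C\ell^{-4}\Lambda_j^6\,\hat v\hat D .
\]
By \eqref{eq:count}, the sum of $\hat u^2$ over near pairs is at most $Ck\|u\|_\Lambda^2$. By \eqref{eq:active} and Cauchy--Schwarz, the total is at most a constant times
\[
\ell^{-1/2}K^{40}\|D\|_\Lambda\Big(\sum_j\Theta_j^2\Gamma_j(v)\Big)^{1/2}+\ell^{-1/2}\|v\|_\Lambda\Big(\sum_j\Xi_j^2\Gamma_j(D)\Big)^{1/2}+\ell^{-1}K^{24}\|v\|_\Lambda\|D\|_\Lambda .
\]
Each of these three terms is at most $\ell^{-1}\sqrt{\V\W}$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:gradient}}\label{sec:gradient}

Let $T\le t_1<\dots<t_n$ be the times of $F$. Let $\nabla_aF\in\R^N$ be its gradient in the variable $X(t_a)$. This vector is supported on the first $k$ coordinates. With $(\mathcal B_t)$ the Brownian filtration, set
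\[
v(t)=\E_x\Big[\sum_{a:\,t_a>t}J_{t,t_a}^*\nabla_aF\ \Big|\ \mathcal B_t\Big].
\]
Between the times $t_a$, the martingale $\E_x[F\mid\mathcal B_t]$ is a function of $(t,X(t))$, with the earlier observations as parameters. This function is smooth by parabolic regularity, and its gradient is $v(t)$. By It\^o's formula, $F=\E_xF+\sqrt2\int v\cdot dB$. Thus
\begin{equation}\label{eq:clark}
v(0)=\nabla\E_xF,\qquad2\,\E_x\int_0^\infty|v|^2dt=\Var_xF.
\end{equation}

The process $J_{0,t}^*v(t)$ is a martingale between the times $t_a$. In particular $|v(0)|^2\le\E_x|v(t)|^2$ for $t<T$, and the second bound of the lemma follows from \eqref{eq:clark}. By martingale representation, $v$ satisfies \eqref{eq:vD} between the times $t_a$, for some $Z$. At $t_a$ it jumps by $-\E_x[\nabla_aF\mid\mathcal B_{t_a}]$, so \emph{only its first $k$ coordinates jump}. It is bounded, and it vanishes from time $t_n$ on.

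By \eqref{eq:top}, $\sum_j\Theta_j^2v_j^2$ is continuous. It is also bounded, nonnegative and zero at time $t_n$. Lemma \ref{lem:energy} with $a=\Theta$ and $M=C$ gives, after localization,
\begin{equation}\label{eq:V}
\E_x\int_0^\infty\V\,dt\le C\,\E_x\int_0^\infty|v|^2dt\le C\Var_xF .
\end{equation}

Fix $i$. Let $D(t)$ be the $i$-th column of $J_{0,t}$, and let $\W_i$ be the corresponding $\W$. Let $\tau(t)$ equal $0$ for $t\le T/2$, equal $1$ for $t\ge T$, and be linear in between. Consider
\[
\Pi(t)=\sum_j\big(1-\tau(t)\chi_j\big)v_jD_j .
\]
This process is bounded, and it is continuous by \eqref{eq:top}. It starts at $\partial_i\E_xF$ and vanishes at time $t_n$. The product $v\cdot D$ has no drift. By \eqref{eq:support}, $\tau'\sum_j\chi_j|v_jD_j|\le C\ell^{-1}K^4\|v\|_\Lambda\|D\|_\Lambda$. Lemma \ref{lem:pair} therefore bounds the drift of $\Pi$ by $C\ell^{-1}\sqrt{\V\W_i}\,\1_{t\ge T/2}$. By Cauchy--Schwarz and \eqref{eq:V},
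\[
|\partial_i\E_xF|^2\le R_i(x)\Var_xF,\qquad\text{where }R_i(x)=C\ell^{-2}\,\E_x\int_{T/2}^\infty\W_i\,dt .
\]
The function $R_i$ does not depend on $F$. Finally, by \eqref{eq:count}, the sum over $i$ of $\|D(t)\|_\Lambda^2$ is at most $k\,r(t)^2$. So \eqref{eq:W} and Lemma \ref{lem:nash} give
\[
\sum_iR_i(x)\le C\ell^{-2}kK(x)^{82}\big(\ell T^{-3}+T^{-2}\big)\le CK(x)^{82}\ell T^{-2}.
\]
This also shows that the drift of $\Pi$ is integrable, which justifies taking expectations above. \qed

\section{The lower bound}\label{sec:lower}

\subsection{Persistence of a perturbation}

The first assertion below is the infinitesimal form of the known monotonicity of gaps in Dyson Brownian motion; see for example \cite{Tsa,AH}.

\begin{lemma}\label{lem:persist}
The matrices $J_{0,t}$ and $J_{0,t}^*$ preserve the cone of nonnegative nonincreasing vectors. Moreover, there are $R,c_0>0$ with the following property. Let $T\ge1$, $n=\lceil(RT)^3\rceil$ and $D(t)=J_{0,t}\1_{\{1,\dots,n\}}$. If $N$ is large enough in terms of $T$, then
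\[
\P\big[D_j(t)\ge c_0\text{ for all }j\le T^3\big]\ge\tfrac78\qquad(0\le t\le3T).
\]
\end{lemma}

\begin{proof}
If $\dot u=-Hu$, the differences $g_j=u_j-u_{j+1}$ solve a linear system. The coefficient of $g_a$ in $\dot g_j$ is $\sum_{i>a}(c_{i,j+1}-c_{ij})$ for $a>j$, and $\sum_{i\le a}(c_{ij}-c_{i,j+1})$ for $a<j$. These coefficients are nonnegative, so the system preserves nonnegativity. This proves the first assertion.

Now use Sections \ref{sec:cutoff} and \ref{sec:ito} with $n$ in place of $k$, so that $\ell=n^{1/3}\ge RT$. Take $R\ge3$, and take $N\ge4n$ so large that $e^{3\kappa T}\le2$. The vector $v(t)=e^{\kappa t}(1,\dots,1)$ satisfies \eqref{eq:vD} with $Z=0$, and $\V\le4n$. Since $0\le D_j\le1$, \eqref{eq:W} and Lemma \ref{lem:rigid} give $\E\int_0^t\W\le Cn\ell$.

The process $\Pi(t)=e^{\kappa t}\sum_j\chi_jD_j$ starts at $n$. By Lemma \ref{lem:pair}, its integrated drift has $L^1$ norm at most $Cn\sqrt{t/\ell}$. The same bound holds for its martingale part, because $\sum_j|\nabla\chi_j|\le CK^{20}n\ell^{-1/2}$. Hence $\E|\Pi(t)-n|\le CnR^{-1/2}$. For $R$ large, it follows that $\sum_j\chi_jD_j\ge n/4$ with probability at least $15/16$.

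Also $\sum_j\chi_j\le CK^4n$, which is at most $C_0n$ with probability at least $15/16$ for a suitable constant $C_0$. On both events, the monotonicity of $D$ gives $n/4\le j+C_0nD_j(t)$ for every $j$. Since $T^3\le n/8$, we can take $c_0=1/(8C_0)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:lower}}

Let $\ell=k^{1/3}\le T$ again, and put
\[
G(x)=\frac1k\sum_{j\le k}x_j,\qquad S=\ell\sum_{0\le a\le T/\ell}G(X(a\ell)),
\]
where $a$ runs over integers. The quantity $\nabla G\cdot J_{0,s}\nabla G$ is at most $1/k$, and it is at most the largest entry of $J_{0,s}=J_{s/2,s}J_{0,s/2}$. By Lemmas \ref{lem:rigid} and \ref{lem:nash}, its expectation is at most $C(\ell+s)^{-3}$. Then \eqref{eq:cov} gives $\Cov(G(X(0)),G(X(t)))\le C(\ell+t)^{-2}$. So $\hat S=\sqrt{\ell/T}\,(S-\E S)$ has variance at most $C$.

Let $F=\arctan\hat S$ and $h(x)=\E_xF$. Then
\[
\nabla P_sh(x)=\sqrt{\ell/T}\;\ell\sum_{0\le a\le T/\ell}\E_x\bigg[\frac{J_{0,s+a\ell}^*\nabla G}{1+(\hat S\circ\theta_s)^2}\bigg].
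\]
By Lemma \ref{lem:persist}, this vector is nonnegative and nonincreasing. Take $n$ and $D$ as in that lemma, and let $s\in[T,2T]$. For a large constant $C_1$ and each $a$, the event
\[
\big\{|\hat S\circ\theta_s|\le C_1,\ \nabla G\cdot D(s+a\ell)\ge c_0\big\}
\]
has probability at least $3/4$. Let $g_s(x)$ be the average over $a$ of its $\P_x$-probability. Then
\[
\sum_{j\le n}\partial_jP_sh\ge c\sqrt{\ell T}\,g_s,\qquad 0\le g_s\le1,\qquad\int g_s\,d\mu\ge\tfrac34 .
\]

Define $\ell',S',F',h',g_s'$ in the same way from $k'$. Note that $\int g_sg_s'\,d\mu\ge1/2$. Chebyshev's sum inequality for two nonincreasing sequences gives
\[
\nabla P_sh\cdot\nabla P_sh'\ge\frac1n\Big(\sum_{j\le n}\partial_jP_sh\Big)\Big(\sum_{j\le n}\partial_jP_sh'\Big)\ge c\,\frac{\sqrt{\ell\ell'}}{T^2}\,g_sg_s' .
\]
The left side is nonnegative for all $s$. So \eqref{eq:cov} yields $\Cov_\mu(P_Th,P_Th')\ge c\sqrt{\ell\ell'}/T$.

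By reversibility and the Markov property, this is the covariance between $F$ evaluated on $t\mapsto X(T+t)$ and $F'$ evaluated on $t\mapsto X(-T-t)$. The means $\E S$ and $\E S'$ are bounded in $N$ by Lemma \ref{lem:rigid}, so they converge along a subsequence. The inequality therefore passes to $\A$. Both variables are bounded by $\pi/2$, so their covariance is at most $\pi^2\alpha_{k,k'}(2T)$. \qed

\section{The Bernoulli property and the failure of $\phi$-mixing}\label{sec:bernoulli}

\subsection{Proof of Theorem \ref{thm:bernoulli}}

A measure preserving flow is \emph{Bernoulli} if its time-one map is isomorphic to the shift of an i.i.d.\ sequence. We use three results from Ornstein theory.
\begin{enumerate}
\item[(a)] A finite-valued stationary sequence whose absolute regularity coefficient tends to zero is isomorphic to an i.i.d.\ sequence \cite{FO}.
\item[(b)] A transformation generated by an increasing sequence of such Bernoulli factors is Bernoulli, possibly of infinite entropy \cite{O70}.
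\item[(c)] Any two Bernoulli flows of infinite entropy are isomorphic \cite{O74}.
\end{enumerate}

Choose refining finite partitions $\mathcal Q_k$, determined by the top $k$ curves on $[0,1]$, which together generate the $\sigma$-algebra of $\A$ on $[0,1]$. By Theorem \ref{thm:main} and (a), each $\mathcal Q_k$ generates a Bernoulli factor of $\theta_1$. By (b), $\theta_1$ is Bernoulli.

We next show that the entropy is infinite. The law of $\A_1(0)$ is log-concave, being a limit of marginals of $\mu_0$. It is not a point mass, by \eqref{eq:tail} below, so it has no atoms. Let $\mathcal Q$ partition its range into $n$ equally likely intervals, and choose $T$ with $\tv_{1,1}(T)\le1/2$. A law on $n$ points at total variation distance $d$ from the uniform law has entropy at least $(1-d)\log n-\log2$. Apply this to the conditional law of the interval containing $\A_1(T)$, given $\A_1$ on $(-\infty,0]$. It shows that the entropy of $\theta_T$ is at least $\frac12\log n-\log2$ for every $n$. The shift of white noise is also a Bernoulli flow of infinite entropy, so (c) completes the proof of (i).

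For (ii) we use Ibragimov's theorem \cite{Ibr}. It concerns a centered, square integrable, strictly stationary sequence whose maximal correlation coefficients satisfy $\sum_m\rho(2^m)<\infty$. It states that the variance of the $n$-th partial sum is $\sigma^2n+o(n)$ for some $\sigma\ge0$, and that the central limit theorem holds if $\sigma>0$. By Theorem \ref{thm:main}, the sequence $(F\circ\theta_m)$ has $\rho(m)=O(1/m)$, so this applies. If $\sigma=0$, the normalized sums tend to zero in $L^2$. \qed

\subsection{Proof of Proposition \ref{prop:phi}}

We use the forward--backward decomposition of Lyons and Zheng \cite{LZ}. Write \eqref{eq:sde} for the stationary process on $[0,T]$ and for its time reversal, and subtract. The drifts cancel, leaving
\[
X_1(T)-X_1(0)=\big(B_1(T)-\tilde B_1(T)\big)/\sqrt2,
\]
where $B_1$ and $\tilde B_1$ are standard Brownian motions. Hence $\P[\A_1(0)-\A_1(T)>a/2]\le2e^{-a^2/(16T)}$. On the other hand, by \cite{RRV},
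\begin{equation}\label{eq:tail}
\P[\A_1(0)>a]=\exp\big(-\tfrac23\beta a^{3/2}(1+o(1))\big)\qquad(a\to\infty).
\end{equation}
Therefore $\P[\A_1(T)>a/2\mid\A_1(0)>a]\to1$, while $\P[\A_1(T)>a/2]\to0$. \qed

\end{document}
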